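# Powers of Elliptic Curves in Hyperelliptic Jacobians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $g\ge 8$ the hyperelliptic curves of genus $g$ whose Jacobian is isogenous to a power of an elliptic curve are not Zariski dense in the hyperelliptic locus, as the Zilber–Pink conjecture predicts. The main step is a height bound, polynomial in the degree, over a base of dimension up to $2g-1$. It is obtained from $G$-functions expanded along a boundary divisor rather than at a point.

## 1. Introduction

Fix $g\ge 8$, and let $\mathcal H_g\subset\mathcal M_g$ be the hyperelliptic locus, an affine variety of dimension $2g-1$. We view both spaces inside $\mathcal A_g$ by the Torelli map. Following questions of Ekedahl and Serre [ES93], many curves have been found whose Jacobians split into elliptic curves. Our first result concerns those for which the factors all agree.

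**Theorem 1.1.** *The complex hyperelliptic curves of genus $g\ge8$ whose Jacobian is isogenous to a power of an elliptic curve are not Zariski dense in $\mathcal H_g$. More precisely, they lie in finitely many proper special subvarieties of $\mathcal A_g$.*

The elliptic curve, the degree of the isogeny and the field of definition may all vary. The statement is the case of the Zilber–Pink conjecture in which $\mathcal H_g$ is intersected with the special curves parametrizing such powers.

Five copies of the elliptic curve are in fact enough. Write $\mathcal E\subset\mathcal M_g(\mathbb C)$ for the set of curves whose Jacobian has an isogeny factor $E^5$, with $E$ an elliptic curve without complex multiplication.

**Theorem 1.2.** *Let $g\ge8$, and let $S_0\subset\mathcal M_g$ be a closed irreducible subvariety over $\overline{\mathbb Q}$ which is affine, Hodge generic, and of dimension between $1$ and $2g-1$. Then $S_0(\mathbb C)\cap\mathcal E$ is not Zariski dense in $S_0$.*

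Both theorems rest on the following bound, where $h$ is the Weil height for a closed affine embedding of $S_0$.

**Theorem 1.3.** *For $S_0$ as in Theorem 1.2 there are a proper closed subset $Z\subset S_0$ and a constant $\kappa$ such that*
$$h(a)\le\kappa\,[\mathbb Q(a):\mathbb Q]^{\kappa}$$
*for all algebraic points $a\in\mathcal E\cap(S_0\setminus Z)$.*

*Remark.* We do not prove that the set in Theorem 1.1 is finite, and we do not treat products of pairwise non-isogenous elliptic curves.

### 1.1 Strategy and Previous Work

Height bounds of this shape come from the $G$-function method of Bombieri [Bom81] and André [And89], which Daw and Orr [DO21] brought to the Zilber–Pink conjecture. One expands periods at a point of a curve, and finds relations among their values at the places where a special point is close to the centre.

We use several ideas developed for curves.

- The interpretation of degenerating periods at finite places through an embedded torus is that of Urbanik [Urb] and Daw–Orr [DO].
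- The vanishing of a commutator at ordinary places is due to Daw–Orr–Papas [DOP].
- The pairing of a point with its Frobenius conjugate, and an interpolation theorem which allows different relations on different classes of places, are from OpenAI's work on curves in $\mathcal A_2$ [OAI1, OAI2].
- Papas [Pap] combined the last two to settle curves in $Y(1)^3$. Our division of the places in §5.2 is parallel to his.

In higher dimension, proximity to a point no longer controls the height, and one must expand along a divisor. Since $S_0$ is affine, its boundary does control the height. Each boundary component carries a flat tensor $\Theta$, which is either a logarithm of monodromy or the idempotent of a separating node (§3). In §4 we prove a version of the interpolation theorem of [OAI2] for such series. The count of linear conditions is the same as there, but our centre is a divisor along which the connection has poles.

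The interpolation argument passes to auxiliary subvarieties whose degree grows with that of the point. These need not be Hodge generic: for instance, curves with an elliptic factor are dense in $\mathcal H_g$. On such subvarieties our relations can become identities. We show that, with one exceptional class, this forces one fixed series $Q$ to vanish as well. The places where $Q$ is small are then treated separately, using subvarieties of bounded degree only (§5). Section 6 is the Pila–Zannier argument.

### 1.2 Additional Related Work

Chen, Lu and Zuo [CLZ] study the Ekedahl–Serre problem inside weakly special subvarieties, and over number fields using Sato–Tate equidistribution. Powers of CM elliptic curves are covered by the André–Oort theorem [Tsi18]. We know of no published result giving Theorem 1.1, in any genus, for elliptic curves without complex multiplication.

### 1.3 Notational Conventions

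- $n_g=g(g+1)/2$.
- $V$ is the first homology of a fibre, with its symplectic form, and $\dagger$ is the adjoint.
- Places $v$ are those of a large Galois number field, each with a chosen embedding in $\mathbb C_v$. They have the usual weights $d_v$, and $|\xi|^+_v=\max(1,|\xi|_v)$.
- $c_v\ge1$ denotes constants depending only on the place of $\mathbb Q$ below $v$, almost all equal to $1$.
- In §§2–6 we replace $S_0$ by the union of its Galois conjugates. Exceptional sets $Z$ are closed, defined over $\mathbb Q$, and contain no component of $S_0$.

## 2. Monodromy of Subvarieties

Let $Y$ be an irreducible subvariety of $\mathcal A_g$ or $\mathcal A_g^2$. Its connected algebraic monodromy group $\operatorname{Mon}(Y)$ is semisimple and normal in the generic Mumford–Tate group [And92]. The weakly special closure $\langle Y\rangle$ is the image of an orbit of $\operatorname{Mon}(Y)(\mathbb R)^+$ [Moo98]. Put $\delta(Y)=\dim\langle Y\rangle-\dim Y$. A subvariety $Y\subset X$ is *weakly optimal* if every strictly larger irreducible subvariety of $X$ has larger $\delta$.

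We use two results [MPT19; DR18; Gao20, Thms. 3.5 and 8.2].

**(AS)** If $\mathcal U$ is an irreducible analytic subset of Siegel space and $Y$ is the Zariski closure of its image, then $\delta(Y)\le\dim\mathcal U^{\rm Zar}-\dim\mathcal U$.

**(Fin)** For each $X$ there are finitely many pairs, consisting of a special subvariety and a normal subgroup $N$ of its Mumford–Tate group, such that for every weakly optimal $Y\subset X$ the variety $\langle Y\rangle$ comes from an $N(\mathbb R)^+$-orbit in one of them.

In this section we work with the closure of $S_0$ in $\mathcal A_g$.

**Lemma 2.1.** *There is an exceptional set $Z$ such that every positive-dimensional irreducible $Y\subset S_{0,\mathbb C}$ not contained in $Z$ satisfies $\delta(Y)\ge n_g-2g+1$. For such $Y$ there is an orthogonal decomposition $V=V'\oplus V''$ into rational subvariations, with $\dim V''\le4$, such that $P=\mathrm{Sp}(V')\times1$ is a simple factor of $\operatorname{Mon}(Y)$.*

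*Proof.* Suppose the inequality fails. Then $Y$ lies in a weakly optimal subvariety $Y^*$ of a component of $S_0$, with $\delta(Y^*)\le\delta(Y)$. As $\dim Y^*\le2g-1$, we have $\langle Y^*\rangle\ne\mathcal A_g$. Since $\mathrm{Sp}_{2g}$ is simple, the special subvariety given by (Fin) is proper. Let $Z$ be the intersection of $S_0$ with these finitely many special subvarieties and their conjugates.

The inequality gives $\dim\langle Y\rangle\ge n_g-2g+2$. By Satake's classification [Sat65], the non-compact simple factors of $\operatorname{Mon}(Y)_{\mathbb R}$ act on mutually orthogonal subspaces $V_i$, of dimensions $2g_i$. The domain of the $i$-th factor has dimension at most $g_i^2/4$, unless that factor is $\mathrm{Sp}(V_i)$.

If all $g_i\le g-3$, then $\dim\langle Y\rangle\le n_g-3(g-3)$. If $g_1\ge g-2$ and the first factor is not $\mathrm{Sp}(V_1)$, then $\dim\langle Y\rangle\le g^2/4+3$. Both are too small for $g\ge8$. So $P$ exists. It is the only factor of its dimension, so it is defined over $\mathbb Q$ and normal in the Mumford–Tate group. ∎

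**Lemma 2.2.** *After enlarging $Z$, there is a finite set $\mathfrak M$ of positive integers with the following property. Let $a,a'\in S_0\setminus Z$, and suppose no isogeny $\psi:A_{a'}\to A_a$ has $\psi^\dagger\psi\in\mathfrak M$. Let $Y\subset S_{0,\mathbb C}^2$ be irreducible, contain $(a,a')$, and have non-constant first projection. Then $\operatorname{Mon}(Y)\supset P\times1$, where $P$ is attached to the first projection.*

*Proof.* Call $Y$ *tied* if the conclusion fails. Then one simple factor of $\operatorname{Mon}(Y)$ maps onto the large factors of both projections. Writing $\dim V'=2g'$, we get $\dim\langle Y\rangle\le n_{g'}+2n_{g-g'}\le n_g$. So $Y$ lies in a weakly optimal $Y^*$ with $\delta(Y^*)\le n_g-1$.

Let $Y_1^*,Y_2^*$ be the projections of $Y^*$. If $Y^*$ were not tied, we would have $\dim\langle Y^*\rangle\ge\dim\langle Y_1^*\rangle+\dim\langle Y_2^*\rangle-3$, and so
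$$\delta(Y^*)\ge2(n_g-2g+1)-3>n_g-1 .$$
Hence $Y^*$ is tied.

Add to $Z$ those first projections of the special subvarieties in (Fin) which are proper. Then the group $N$ attached to $Y^*$ surjects onto the first factor $\mathrm{Sp}_{2g}$. As $Y^*$ is tied, $N$ is the graph of conjugation by a rational similitude. This similitude is a morphism of Hodge structures, because the Mumford–Tate group normalizes $N$. Scale the finitely many similitudes to be integral, and let $\mathfrak M$ consist of their multipliers. ∎

## 3. $G$-functions Along the Boundary

### 3.1 The Series $\Theta$

The normalization of $\overline{\mathcal M}_g$ in level $15$ is a projective $\mathbb Z$-scheme carrying a stable curve [dJ96, 2.24]. Resolving the closure of the preimage of $S_0$, we obtain:

- a smooth projective $\mathbb Q$-variety $\overline S$, on which the singular curves lie over a simple normal crossing divisor $\partial$;
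- a normal projective $\mathbb Z$-model of $\overline S$ carrying a stable curve $f$, with semi-abelian Jacobian $\mathcal G$.

Put $S=\overline S\setminus\partial$, and enlarge $Z$ so that $S\to S_0$ is finite away from $Z$. Let $\mathcal V$ be the dual of $R^1f_*(\mathcal O\to\omega)$. It is a vector bundle on the model. On $\overline S$ it is the canonical extension of de Rham homology, and its residues have square zero.

To each component $\Delta$ of $\partial$ we attach an endomorphism of $\mathcal V|_\Delta$.

- If the generic toric rank on $\Delta$ is positive, we say $\Delta$ is *toric* and take the residue.
- Otherwise $\Delta$ is *of product type*. We choose a separating node of the generic curve and take the projector onto the Jacobian of one side. It is defined over $\mathbb Q(\Delta)$ because of the level structure [Sil92].

In both cases the endomorphism extends uniquely to a flat holomorphic section $\Theta$ of $\operatorname{End}\mathcal V$ near $\Delta$. In the toric case $2\pi i\Theta$ is, up to sign, the logarithm of monodromy. It is integral, and its associated symmetric form is semidefinite. In the product case $\Theta$ is an integral self-adjoint idempotent other than $0$ and $1$.

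Cover $\Delta$ by finitely many affine charts $U$. Each has a frame of $\mathcal V$ and étale coordinates adapted to $\partial$, the first of which, $t$, cuts out $\Delta$. Fix a closed affine embedding of $U$.

**Lemma 3.1.** *On $U$ we can write $\Theta=\sum_kt^k\Theta_k$. The entries of $\Theta_k$ are polynomials over $\mathbb Q$ in the affine coordinates, of degree $O(k+1)$, with $v$-adic norm at most $c_v^{k+1}\max(1,|k!|_v^{-4})$.*

*Proof.* Write $\nabla_{t\partial_t}=t\partial_t+\Gamma$ on $\operatorname{End}\mathcal V$. Then $t$ divides $\Gamma^4$. If $\nabla_{t\partial_t}\Theta_{<k}=t^k\rho_k$, take
$$\Theta_k=-\sum_{i<4}k^{-i-1}(-\Gamma)^i\rho_k,\qquad\text{so that}\qquad\rho_{k+1}=\partial_t\Theta_k+k^{-4}(\Gamma^4/t)\rho_k .$$
The bounds follow by induction. At infinite places the factor $O(k)$ produced by $\partial_t$ is cancelled by $k^{-1}$. ∎

Choose $c_v$ large, and then a constant $C$ large. Call $v$ *relevant* for $s\in(U\cap S)(\overline{\mathbb Q})$ if
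$$|s|_v\le c_v,\qquad|t(s)|_v\le c_v^{-C}|p|_v^{C/(p-1)} .$$
Here $p$ is the residue characteristic, and the last factor is omitted at infinite places. At a relevant place $\Theta(s)$ converges, and its tail of order $M$ is at most $c_v^{O(1)}|t(s)|_v^{M/2}$. At an infinite place the sum is the flat section described above.

### 3.2 Values at Finite Places

Let $v\mid p$ be relevant for $s$. Let $G$ be the geometric special fibre of $\mathcal G$ at $s$, with torus $T$ and abelian quotient $G^{\rm ab}$. Put
$$\Lambda=\operatorname{End}(T)_{\mathbb Q}\times\operatorname{End}(G^{\rm ab})_{\mathbb Q}.$$
The monodromy pairing of $A_s$ and the Rosati involution give a positive involution $\dagger$ on $\Lambda$. Let $\operatorname{Tr}$ be twice the trace on $X_*(T)$ plus the usual trace on $G^{\rm ab}$.

**Lemma 3.2.** *The space $\mathcal V_s\otimes\mathbb C_p$ has a filtration, functorial in $A_s$ and stable under $\Theta(s)$. On its graded space $\Lambda$ acts with trace $\operatorname{Tr}$, and homomorphisms act through their reductions. The operator $\Theta(s)$ acts there by zero if $\Delta$ is toric, and through a self-adjoint idempotent $e\in\operatorname{End}G$ if $\Delta$ is of product type. The formation of $e$ commutes with $\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$.*

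*Proof.* Vary $t$ while keeping the other étale coordinates fixed. By the inverse function theorem this gives a disc through $s$, centred at a point $s_0$ which lies on $\Delta$ and on no other component of $\partial$. The whole disc reduces to one point of the model, and $\Theta$ is horizontal on it.

Over the completed local ring at that point, the Raynaud extension gives de Rham homology a functorial horizontal filtration [FC90, III.9]. The outer graded pieces come from constant lattices. The middle one is the homology of an abelian scheme lifting $G^{\rm ab}$. On the disc, parallel transport identifies it functorially with the crystalline homology of $G^{\rm ab}$ [BO83; Ogu84, §3]. So the graded bundle is constant, and homomorphisms of fibres act on it through their reductions.

In the toric case, adjoin $\log t$ to solve the connection near the centre. The substitution $\log t\mapsto\log t+1$ acts on solutions by $\exp(-\Theta)=1-\Theta$. It preserves horizontal subbundles and is trivial on constant ones, which proves the claim.

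In the product case $\Theta(s_0)$ is an endomorphism of the abelian variety $\mathcal G_{s_0}$, and we take $e$ to be its reduction. This is the projector attached to a separating node of the stable reduction of the curve $s$. It is therefore self-adjoint for both the polarization and the monodromy pairing of $A_s$. That pairing identifies the two outer graded pieces, which gives the action of $\Lambda$ and its trace. ∎

### 3.3 The Size of Homomorphisms

Let $s\in S(\overline{\mathbb Q})$ lie over $a\notin Z$, and put $d=[\mathbb Q(s):\mathbb Q]$ and $H=\max(2,h(a))$. The coordinates of $s$ in any chart containing it have height $O(H)$.

**Lemma 3.3.** *Let $s\in U$, let $s'$ be a conjugate of $s$, and let $x:A_{s'}\to A_s$ be a homomorphism with $\operatorname{tr}(x^\dagger x)\le(dH)^{O(1)}$. Its matrix in the frame of $U$ has height $O(H+\log d)$. If $v$ is relevant for $s$ and $s'$, then $|x|_v\le c_v^{O(1)}$ for finite $v$, and $|x|_v\le(dH)^{O(1)}$ for infinite $v$.*

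*Proof.* At a finite place, the lattice $H^1(\mathcal O\to\omega)$ is the Lie algebra of the canonical extension of the Néron model [Cai10], so $x$ preserves it. At an infinite place the Hodge norm of $x$ is at most $(dH)^{O(1)}$. The Hodge metric differs from a smooth metric on $\mathcal V$ by at most a power of the local height of $\partial$ [CKS86], which is $O(dH)$. Finally, the frame of $U$ and its dual have norm at most $(c_v|s|_v^+)^{O(1)}$ for the model lattice or the smooth metric. ∎

## 4. A Hasse Principle in Several Variables

### 4.1 Effective Algebra

In this section the number of variables is fixed. The *complexity* of an integer polynomial is the maximum of its degree and its logarithmic norm. The complexity of an irreducible affine $\mathbb Q$-variety is the maximum of its degree and its projective height. Let $D\ge2$. We use two standard facts.

1. If a variety and a polynomial have complexity at most $D$, the components of their intersection have complexity $D^{O(1)}$ [BGS94].
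2. For ideals generated in degree at most $D$, the degrees occurring in Gröbner bases, eliminations, ideal quotients and membership certificates are $D^{O(1)}$ [Her26, Dub90].

**Lemma 4.1.** *Let $Y$ have complexity at most $D$ and ideal $\mathfrak p$. Then $\mathfrak p$ is generated in degree $D^{O(1)}$. Among polynomials of degree at most $k$, it is cut out by linear equations over $\overline{\mathbb Q}$ of height $(kD)^{O(1)}$.*

*Proof.* The elements of $\mathfrak p$ of degree at most $D$, which include the equations of general linear projections, define $Y$ as a set, and as a scheme at its smooth points. Saturating by a Jacobian minor gives $\mathfrak p$, and fact 2 applies.

For the second claim, suppose $\dim Y>0$ and choose a coordinate which is non-constant on a complex component. It omits at most $D$ values. So at least $kD+1$ of the slices on which it equals $0,1,\dots,(k+1)D$ are non-empty. By Bézout's theorem, a polynomial of degree at most $k$ vanishing on them lies in $\mathfrak p$. By induction and fact 1, membership is tested by evaluation at points of height $(kD)^{O(1)}$. ∎

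Say that $\xi\in Y(\overline{\mathbb Q})$ is *$D'$-generic* on $Y$ if every polynomial of complexity at most $D'$ vanishing at $\xi$ vanishes on $Y$.

**Lemma 4.2.** *Given $\kappa$, a point $\xi$ and $D_0\ge2$, there are $D\in[D_0,D_0^{O_\kappa(1)}]$ and a variety $Y\ni\xi$ of complexity at most $D$ on which $\xi$ is $D^\kappa$-generic.*

*Proof.* Start with affine space. Whenever genericity fails, cut by the offending polynomial, take a component through $\xi$, and increase $D$ according to fact 1. The dimension drops each time. ∎

For $\kappa$ large, genericity has the following consequence. Consider finitely many rational functions on $Y$ whose numerators and denominators have complexity $D^{O(1)}$. A fixed $\mathbb Q$-constructible condition on their values holds at $\xi$ if and only if it holds at the generic point of $Y$.

### 4.2 The Principle

Let $W$ be the product of an affine space with either a chart $U$ or the *doubled chart*
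$$\{(s,s',w)\in U\times U\times\mathbb A^1:\ t(s')=w\,t(s)\}.$$
We take $t=t(s)$ as one of its coordinates. On the doubled chart a place is relevant if it is so for $s$ and $s'$ and $|w|_v=1$.

A *period series* is a polynomial over $\mathbb Q$ in the coordinates of $W$ and the entries of $\Theta(s)$ and $\Theta(s')$. It has an expansion $R=\sum t^kR_k$ with bounds of the type in Lemma 3.1. We fix finitely many period series. A *branch* of $Y\subset W$ is an irreducible component of the analytic germ of $Y(\mathbb C)$ at a point where $t=0$.

**Theorem 4.3.** *For $\kappa$ large the following holds. Let $Y\subset W$ have complexity at most $D$, and let $\xi$ be $D^\kappa$-generic on $Y$ and lie off the boundary. Let $\mathcal R$ be a set of integer combinations of the fixed series, with coefficients at most $\exp D$. Suppose that on no branch of $Y$ do all members of $\mathcal R$ vanish identically. Let $\Sigma$ be a set of relevant places at which*
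$$|R(\xi)|_v\le(c_v|\xi|^+_v)^{O(1)}\,|t(\xi)|_v^{D^\kappa}\qquad(R\in\mathcal R).$$
*Then*
$$\lambda(\Sigma):=\sum_{v\in\Sigma}d_v\log|t(\xi)|_v^{-1}\le\frac{h(\xi)}D+D^\kappa\Big(1+\sum_{v\in\Sigma}d_v\log|\xi|_v^+\Big).$$

*Proof.* Let $r=\dim Y$. If $r=0$ then $\lambda(\Sigma)\le h(\xi)\ll D$, so assume $r\ge1$.

*Step 1: orders of vanishing.* Suppose first that $Y$ meets $t=0$. Choose rational linear forms $u=(u_1,\dots,u_{r-1})$ which are algebraically independent on each component of $Y\cap\{t=0\}$. A very general complex fibre of $u$ is a reduced curve of degree at most $D$. It has at most $D$ branches at $t=0$, and on each some member of $\mathcal R$ is non-zero. So some combination $R$ of boundedly many members, with integer coefficients at most $D$, is non-zero on all of them.

We claim that $R$ has order $O(D^2)$ on each. Let $X$ be the smooth projective model of a component of the curve, and $o\in X$ the centre of a branch. The genus of $X$ is at most $D^2$, and the set $B$ of its points mapping to the boundary has $O(D)$ elements.

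We can write $R=\langle\eta,\Phi\rangle$. Here $\Phi$ is a flat holomorphic section near $o$ of a fixed sum of tensor constructions on the pullbacks of $\mathcal V$, and $\eta$ is a rational section of the dual with $O(D)$ poles. Let $\mathcal N$ be the saturated subbundle generated by $\eta$ and its derivatives, and $\rho$ its rank. Its residues are nilpotent, so $\deg\mathcal N=0$. The Wronskian
$$\eta\wedge\nabla\eta\wedge\dots\wedge\nabla^{\rho-1}\eta$$
is a non-zero rational section of $\det\mathcal N\otimes\Omega_X(B)^{\otimes\rho(\rho-1)/2}$ with $O(D)$ poles. Hence it has $O(D^2)$ zeros.

The functional $\Phi|_{\mathcal N}$ is non-zero. It does not vanish at $o$, since otherwise its leading term would be an eigenvector of the residue with non-zero eigenvalue. Contracting the Wronskian with $\Phi$ produces only terms divisible by logarithmic derivatives of $R$. So the Wronskian has order at least $\operatorname{ord}_oR$ at $o$, which proves the claim.

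It follows that the $t$-adic completion of $\mathbb Q[Y]\otimes_{\mathbb Q[u]}\mathbb Q(u)$, modulo $R$, has dimension at most some $\nu=O(D^3)$ over $\mathbb Q(u)$. This quotient is killed by $t^\nu$. Therefore the ideal
$$J=(\mathfrak p,\ R_{\le\nu},\ t^{\nu+1}):t^\nu$$
contains $\mathfrak p$, $t$ and a non-zero element of $\mathbb Q[u]$. Its zero set has dimension at most $r-2$. If $Y$ does not meet $t=0$, take $R=0$ and $\nu=0$, so that $J=(1)$.

*Step 2: an auxiliary polynomial.* Let $n>\nu$, $M=4Dn$ and $\mathfrak a=(\mathfrak p,R_{<M},t^M)$. Let $(f_i)$ be a Gröbner basis of $J$ for a degree order. By fact 2 and the linear growth of $\deg R_k$, there is $L=D^{O(1)}$ with $\deg f_i\le L$ and
$$t^\nu f_i\equiv\sum_{k\ge1}t^{\nu+k}f_{ik}\pmod{\mathfrak a},\qquad\deg f_{ik}\le Lk .$$
By repeated division, any $F_0$ of degree at most $n$ satisfies
$$t^\nu F_0\equiv\sum_{k<M}t^{\nu+k}r_k\pmod{\mathfrak a},$$
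where $r_k$ is a combination of standard monomials of degree at most $n+Lk$.

A standard monomial has at most $r-2$ exponents that are $\ge L$, and there are no standard monomials if $J=(1)$. So the classes of the $t^\nu F_0$ modulo $\mathfrak a$ span a space of dimension at most $D^{O(1)}n^{r-1}$. The $F_0$ modulo $\mathfrak p$ span a space of dimension at least $n^r/r!$. For some $n=D^{O(1)}$ we therefore find $F\notin\mathfrak p$, of degree at most $2n$, with
$$F\equiv G_1R_{<M}+G_2t^M\pmod{\mathfrak p}.$$
By fact 2 we may take $\deg G_i\le D^{O(1)}$. By Lemma 4.1 the triples $(F,G_1,G_2)$ satisfying this congruence with these degree bounds form a rational vector space of height $D^{O(1)}$. It has an integral basis of complexity $D^{O(1)}$ [BV83], and some basis element has $F\notin\mathfrak p$. Genericity gives $F(\xi)\ne0$.

*Step 3: the product formula.* For $v\in\Sigma$, the hypothesis and the tail estimate show that $R_{<M}(\xi)$, and hence $F(\xi)$, carries a factor $|t(\xi)|_v^{M/2}$. Elsewhere we use $\deg F\le2n$. Thus
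$$\tfrac M2\lambda(\Sigma)\le2n\,h(\xi)+D^{O(1)}\Big(1+\sum_{v\in\Sigma}d_v\log|\xi|_v^+\Big).$$
Divide by $M/2=2Dn$. ∎

We will test the hypothesis on branches by monodromy. Suppose a period series vanishes on a branch, and let $Y_{\mathbb C}$ be the complex component containing it. By analytic continuation it vanishes at every point of $Y_{\mathbb C}$ off the boundary, and still does so when $\Theta$ is conjugated by any element of the monodromy group. After replacing $\xi$ by a conjugate we may assume $\xi\in Y_{\mathbb C}$.

**Lemma 4.4.** *Suppose $Y$ has complexity at most $D$, and that Lemma 2.1 applies to the image of $Y_{\mathbb C}$ under the first projection. Then there is a matrix of rational functions on $Y$, of complexity $D^{O(1)}$, whose largest generalized eigenspace on $Y_{\mathbb C}$ is $V'$.*

*Proof.* Choose integer linear forms $u_1,\dots,u_r,\theta$ of size $D^{O(1)}$, such that $u$ is a Noether normalization of the projective closure of $Y$ and $\theta$ generates $\mathbb Q(Y)$ over $\mathbb Q(u)$. Let $\Pi(u,\theta)$ be the minimal polynomial.

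A horizontal rational endomorphism of $\mathcal V$ is regular for the canonical extension. So its entries are integral over $\mathbb Q[u]$ and have poles of bounded order at infinity. After multiplication by $\partial\Pi/\partial\theta$ they become polynomials in $u,\theta$ of degree $O(D)$. The same is true of the coordinates of $W$. By Lemma 4.1, $\Pi$ and the expressions for the coordinates have complexity $D^{O(1)}$.

Horizontality is then a linear system of height $D^{O(1)}$, so it has a basis of solutions of that complexity. These span the commutant of monodromy. The commutant acts on $V'$ by scalars and contains the projector onto $V'$. So some integer combination with coefficients at most $4$ has an eigenvalue on $V'$ which does not occur on $V''$. ∎

## 5. Height Bounds

### 5.1 Setup

Let $a\in\mathcal E\cap(S_0\setminus Z)$ be algebraic, with $s,d,H$ as in §3.3, and put $\ell=d+\log H$. We may assume $H\ge d$.

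The estimates of Masser–Wüstholz [MW94] and Gaudron–Rémond [GR14] give an isogeny of degree $(dH)^{O(1)}$ from $A_s$ to a product of simple abelian varieties. So the factor $E$ has Faltings height $O(H)$. They then give a basis of $\operatorname{End}(E\times A_s)$ of Rosati norm $(dH)^{O(1)}$. Orthogonalizing, we obtain non-zero maps $\iota_1,\dots,\iota_5:E\to A_s$ of such norm with $\iota_i^\dagger\iota_j=0$ for $i\ne j$. Put
$$x_{ij}=\iota_i\iota_j^\dagger\in\operatorname{End}A_s,\qquad x=(x_{ij}).$$
These are defined over $\mathbb Q(s)$, and Lemma 3.3 applies to them.

The coordinates of $S_0$ are regular on $S$, so $H$ is bounded by a multiple of the height attached to $\partial$, plus a constant. If $c_v=1$ and $|s|_v\le1$, a non-relevant place with $|t(s)|_v<1$ has $p\le Cd+1$, because its ramification index in $\mathbb Q(s)$ is at most $d$. Such places contribute $O(1+\log d)$ in total. Hence
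$$H\ll\ell+\sum_U\lambda(\Sigma_U),\tag{1}$$
where $\Sigma_U$ is the set of places relevant for $s$ in $U$.

Fix a chart $U$. Regarding the entries of $x$ as coordinates, define period series
$$\varphi=\big(\operatorname{tr}(x_{ij}\Theta)\big)_{i,j},\qquad
Q=\begin{cases}\operatorname{tr}(x_{12}\Theta)&\Delta\text{ toric},\\[2pt] \operatorname{tr}\big([x_{11}\Theta x_{21},\,x_{11}\Theta x_{31}]^2\big)&\Delta\text{ of product type}.\end{cases}$$
In the product case put $u_{ij}=\iota_i^\dagger\Theta\iota_j$, a $2\times2$ matrix. Since $\iota_1^\dagger\iota_1$ is a scalar, $Q$ equals $(\iota_1^\dagger\iota_1)^4\operatorname{tr}([u_{12},u_{13}]^2)$.

### 5.2 Constructing Relations

**Proposition 5.1.** *At each $v\in\Sigma_U$, either $Q(s,x)=0$ or one of the following holds.*

1. *$\Delta$ is toric, and $\varphi(s,x)$ is proportional to a non-zero integer matrix $\mathbf n$ with $\log|\mathbf n|\ll\ell$.*
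2. *$\Delta$ is of product type, and $\varphi(s,x)$ is an integer matrix $\mathbf n$ with $\log^+|\mathbf n|\ll\ell$.*
3. *$\Delta$ is of product type, and $\varphi(s,x)=\varphi(s',x')$ for a conjugate $(s',x')$ such that $v$ is relevant on the doubled chart. No isogeny $\psi:A_{s'}\to A_s$ has $\psi^\dagger\psi\in\mathfrak M$.*
4. *The same equality holds, and there is such an isogeny $\psi$, with multiplier $m$. Put $x''=\psi x'\psi^{-1}$ and $\Theta''=\psi\Theta(s')\psi^{-1}$. Then $\operatorname{tr}(\Theta\Theta'')=c$ for some $c\in\frac1m\mathbb Z\cap[0,2g]$, and $(x'',c)\ne(x,\operatorname{tr}\Theta)$.*

*Grouping the places by these data gives $O(d)$ classes of types 1–3 and $O(1)$ classes of type 4.*

*Proof.* At an infinite place, $2\pi i\varphi$ or $\varphi$ is integral, of size $(dH)^{O(1)}$ by Lemma 3.3. This gives $Q=0$, type 1 or type 2, and $\mathbf n$ depends only on the embedding of $\mathbb Q(s)$. At a finite place with $\Delta$ toric, Lemma 3.2 gives $Q=0$.

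Now let $v\mid p$ and let $\Delta$ be of product type. By Lemma 3.2 the entries $\operatorname{Tr}(\bar x_{ij}e)$ of $\varphi$ are integers. By positivity their size is $(dH)^{O(1)}$. If $p$ divides a member of $\mathfrak M$, we assign $v$ to type 2.

Otherwise let $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$ lift Frobenius, and put $(s',x')=\sigma(s,x)$. The series $\varphi$ has rational coefficients and $\sigma$ fixes integers, so $\varphi(s,x)=\varphi(s',x')$. If there is no $\psi$, we are in type 3.

If there is one, then $\Theta''$ acts through the self-adjoint idempotent $e''=\bar\psi e^{(p)}\bar\psi^{-1}$. The number $c=\operatorname{Tr}(ee'')$ lies in the stated set. It remains to show that $Q=0$ when $x''=x$ and $c=\operatorname{tr}\Theta$.

In that case $\operatorname{Tr}((e-e'')^2)=0$, so $e=e''$ in $\Lambda$. Hence $\pi=\bar\psi\circ\mathrm{Frob}\in\operatorname{End}G$ commutes with $e$ and with every $\bar x_{ij}$. The two elements $\bar x_{11}e\bar x_{j1}$, for $j=2,3$, lie in $\bar x_{11}\Lambda\bar x_{11}$, which is the endomorphism algebra of the reduction of $E$. If this reduction is a torus, the algebra is $\mathbb Q$. Otherwise it is a quadratic field or a quaternion algebra, in which $\pi$ induces an element of norm $mp$. As $p\nmid m$, this element is not rational, so its centralizer is commutative. In both cases the two elements commute, and $Q=0$. ∎

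In type 1 we group together proportional matrices $\mathbf n$. The relations are then the $2\times2$ minors formed from $\varphi$ and $\mathbf n$.

### 5.3 Ruling out Functional Relations: Bounded Complexity

**Lemma 5.2.** *Let $\varepsilon>0$. There are an integer $M_0$ and an enlargement of $Z$ such that $\lambda(\Sigma)\le\varepsilon H+O_\varepsilon(\ell)$ whenever $\Sigma$ is:*

- *(a) the set $\Sigma_0$ of $v\in\Sigma_U$ where $Q(s,x)=0$ or $|Q_{\le M_0}(s,x)|_v\le|t(s)|_v^{M_0}$;*
- *(b) a class of type 1; or*
- *(c) a class of type 4.*

*Proof.* Take $\xi=(s,x)$, $(s,x,\mathbf n)$ or $(s,s',w,x,x',\psi)$ respectively. By Lemma 3.3, $h(\xi)\ll H$ and $\sum_\Sigma d_v\log|\xi|_v^+\ll\ell$.

Apply Lemma 4.2 with $D_0$ a large constant depending on $\varepsilon$. Then $D$ is bounded, so $Y$ belongs to a finite list. Choose $M_0\ge2D^\kappa$ for all these $D$. Add to $Z$ the closures of the images of those $Y$ which dominate no component of $S_0$. For the remaining $Y$, monodromy on the first factor is $\mathrm{Sp}(V)$, because $S_0$ is Hodge generic. By Theorem 4.3 it suffices to show that the relations at $\xi$ cannot survive conjugation by all of $\mathrm{Sp}(V)$.

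*Toric cases.* The conjugates of $\Theta$ span $\mathfrak{sp}(V)$. So the resulting values of $\varphi$ span all alternating $5\times5$ matrices. This settles (b) and the toric case of (a).

*Product case of (a).* Over $\mathbb C$, write $V=(\mathbb C^2)^g$ with the $\iota_i$ proportional to the first five inclusions. Self-adjoint idempotents of equal rank are conjugate. Replacing $\Theta$ by $1-\Theta$, which does not change $Q$, we may assume its rank is at most $g$.

For general $\alpha,\beta\in M_2(\mathbb C)$, take the orthogonal projector onto the image of $(1,\alpha,\beta,0,\dots,0):\mathbb C^2\to V$. Add to it enough coordinate projectors beyond the third to reach the required rank. Then $u_{12}$ and $u_{13}$ are proportional to $\alpha^\dagger$ and $\beta^\dagger$, and $Q\neq0$.

*Case (c).* Being the matrix of an isogeny with multiplier $m$ is a constructible condition. By genericity it holds along $Y$, so monodromy acts on $\Theta$ and $\Theta''$ diagonally. Suppose the relations vanish on a branch. Then at $\xi$ we have
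$$\operatorname{tr}(y\,\gamma\Theta\gamma^{-1})=\operatorname{tr}(y''\gamma\Theta''\gamma^{-1})$$
for all $\gamma\in\mathrm{Sp}(V)$ and all self-adjoint $y$ in the span of the $x_{ij}$.

The traceless self-adjoint operators form a non-trivial irreducible representation. Writing a subscript $0$ for traceless parts, we get $y_0\otimes\Theta_0=y''_0\otimes\Theta''_0$. So $y_0''=b\,y_0$ and $\Theta_0''=b^{-1}\Theta_0$ for a single constant $b$. The rank two operators $x_{11}$ and $x_{11}''$ have the same eigenvalues, which forces $b=1$. Thus $y''=y$ and $\Theta''=\Theta$.

The self-adjoint $y$ generate the algebra spanned by the $x_{ij}$, so $x''=x$. The last relation then gives $c=\operatorname{tr}\Theta$. This is excluded in type 4. ∎

### 5.4 Ruling out Functional Relations: Growing Complexity

**Lemma 5.3.** *With $\varepsilon$ and $M_0$ as above, every class $\Sigma$ of type 1, 2 or 3 satisfies*
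$$\lambda(\Sigma\setminus\Sigma_0)\le\varepsilon H/d+O_\varepsilon(\ell^{O(1)}),$$
*with the possible exception of one class of type 1.*

*Proof.* We may assume $\Sigma\not\subset\Sigma_0$. Put
$$z=t(s)^{M_0}/Q_{\le M_0}(s,x),$$
so that $|z|_v\le1$ on $\Sigma\setminus\Sigma_0$. Take $\xi=(s,x,z)$ in types 1 and 2, and adjoin $(s',w,x')$ in type 3. Then $h(\xi)\ll_\varepsilon H$.

Apply Lemma 4.2 with $D_0$ a large multiple of $\ell$. In types 1 and 2 the point $\xi$ and the variety $Y$ do not depend on the class, and we treat $\mathbf n$ as coefficients of the relations. Theorem 4.3 gives the bound unless the relations vanish on a branch of $Y$. Suppose they do.

By genericity $z\,Q_{\le M_0}=t^{M_0}$ on $Y$. If $Q$ vanished on the branch, then $t^{M_0+1}$ would divide $t^{M_0}$ there. So
$$Q\text{ does not vanish identically on the branch.}\tag{2}$$

The function $t$ is non-constant on $Y_{\mathbb C}$, so Lemma 2.1 gives $V=V'\oplus V''$ and the group $P$. The relations persist when $\Theta$ is conjugated by $P$. In type 3 this may be done with $\Theta(s')$ held fixed, by Lemma 2.2.

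*The position of $x$.* We claim that at a general point of $Y_{\mathbb C}$ there are linear maps $\iota_i=\iota_i'+\iota_i'':\mathbb C^2\to V'\oplus V''$ such that:

- (i) $x_{ij}=\iota_i\iota_j^\dagger$, and $\iota_i^\dagger\iota_j=0$ for $i\ne j$;
- (ii) the $\iota_i''$ span a space of dimension at most $2$;
- (iii) a general combination $\iota$ of the $\iota_i$ has $\iota'$ injective;
- (iv) the operators $\iota_i'\iota_j'^\dagger-\iota_j'\iota_i'^\dagger$ span a space of dimension at least $2$.

At $\xi$, the space $V''$ is the homology of an abelian subvariety of dimension at most $2$. Since $E$ has no complex multiplication, (ii) holds. So the $\iota_i'$ span at least three dimensions of homomorphisms from $E$, which gives (iii) and (iv). The claim is a constructible condition on the coordinates and on the matrix of Lemma 4.4. It therefore passes from $\xi$ to the generic point.

We now work at a general point, and use superscripts for blocks with respect to $V'\oplus V''$.

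*Types 2 and 3.* Let $y=\iota\iota^\dagger$ with $\iota$ as in (iii). The function
$$\gamma\longmapsto\operatorname{tr}(y^{11}\gamma\Theta^{11}\gamma^{-1})+2\operatorname{tr}(y^{21}\gamma\Theta^{12})$$
is constant on $P$. Replacing $\gamma$ by $-\gamma$ shows that the second term vanishes and the first is constant.

The block $y^{11}$ has rank two, so it is not scalar. By irreducibility $\Theta^{11}$ is a scalar $b$. Since $P$ spans $\operatorname{End}V'$, we also get $\Theta^{12}\iota''\iota'^\dagger=0$. As $\iota'^\dagger$ is surjective, $\Theta^{12}\iota''=0$. This holds for general $\iota$, hence for all $\iota_i$.

For $i\ne j$ it follows that $u_{ij}=\iota_i''^\dagger(\Theta-b)\iota_j''$. By (ii) the $\iota''_i$ are combinations of two maps $\rho_1,\rho_2$. The matrices $\rho_k^\dagger(\Theta-b)\rho_k$ are self-adjoint of size two, hence scalar. The matrix $\rho_1^\dagger(\Theta-b)\rho_2$ commutes with its adjoint. So $u_{12}$ and $u_{13}$ commute and $Q=0$, contradicting (2).

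*Type 1.* For $\gamma\in P$, the value of $\varphi$ on $\gamma\Theta\gamma^{-1}$ lies in the line $\mathbb C\mathbf n$. Averaging over $\pm\gamma$ removes the off-diagonal blocks. If $\Theta^{11}\ne0$, differences of its conjugates span $\mathfrak{sp}(V')$, and (iv) gives a contradiction. So $\Theta^{11}=0$. Semidefiniteness then gives $\Theta\in\mathfrak{sp}(V'')$.

For $N\in\mathfrak{sp}(V'')$, the expression $\operatorname{tr}(x_{ij}N)$ is an alternating bilinear form in $\iota_i''$ and $\iota_j''$. By (ii), the matrices so obtained span a space of dimension at most one. This space depends only on the point of $Y$. By (2), $\varphi$ is not identically zero, so the space is $\mathbb C\mathbf n$. Since $Y$ is independent of the class and is irreducible over $\mathbb Q$, this can happen for only one class. ∎

### 5.5 Proof of 1.3

Apply Lemma 5.2 to $\Sigma_0$, to the classes of type 4, and to the exceptional class of type 1. Apply Lemma 5.3 to the other $O(d)$ classes. This gives
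$$\lambda(\Sigma_U)\le O(\varepsilon H)+O_\varepsilon(\ell^{O(1)}),$$
with the first constant independent of $\varepsilon$. For $\varepsilon$ small, (1) yields $H\ll(d+\log H)^{O(1)}$, and hence $H\ll d^{O(1)}$. Finally $d\ll[\mathbb Q(a):\mathbb Q]$. ∎

## 6. The Pila–Zannier Argument

We now prove Theorem 1.2, by showing that $\mathcal E\cap(S_0\setminus Z)$ is finite.

Every point of $\mathcal E$ lies on a special subvariety of dimension $n_{g-5}+1$, and such subvarieties are defined over $\overline{\mathbb Q}$. If a point of $\mathcal E\cap S_0$ is not algebraic, its $\overline{\mathbb Q}$-Zariski closure $Y$ has positive dimension and $\delta(Y)\le n_{g-5}$. By Lemma 2.1 it lies in $Z$. So only algebraic points remain. If there are infinitely many, their degrees $d$ are unbounded, by Theorem 1.3 and Northcott's theorem.

Let $\mathcal T$ be the variety of tuples $(x_{ij})_{i,j\le5}$ in $\operatorname{End}\mathbb C^{2g}$ such that
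$$x_{ij}^\dagger=x_{ji},\qquad\operatorname{rank}x_{ii}=2,\qquad x_{ij}x_{kl}=\delta_{jk}N_j\,x_{il}$$
for some non-zero scalars $N_j$. Such a tuple decomposes $\mathbb C^{2g}$ as $(\mathbb C^2\otimes\mathbb C^5)\oplus\mathbb C^{2g-10}$. The Lagrangians stable under it form a variety of dimension $1+n_{g-5}$.

Let $\mathfrak F$ be the Siegel fundamental domain. Consider the set of pairs $(x,\tau)\in\mathcal T(\mathbb R)\times\mathfrak F$ such that $\tau$ maps into $S_0$ and $x$ preserves the Hodge filtration at $\tau$. It is definable in $\mathbb R_{\rm an,exp}$ [PS13].

The conjugates of one of our points give $\gg d$ elements of this set, with distinct $\tau$ and with $x$ integral. By the matrix lemma [Aut13] we have $\operatorname{tr}\operatorname{Im}\tau\ll dH$. The Hodge norm of $x$ is $(dH)^{O(1)}$, so by Theorem 1.3 the entries of $x$ are $\ll d^{O(1)}$.

The counting theorem [HP16, Cor. 7.2] applies when a definable set has more than $c_\epsilon T^\epsilon$ distinct second coordinates among points whose first coordinate is rational of height at most $T$. For $d$ large it gives a continuous path $(x(r),\tau(r))$, $0\le r\le1$, in our set. The path is analytic on $(0,1)$, the map $x(\cdot)$ is semi-algebraic, $\tau(\cdot)$ is non-constant, and $\tau(0)$ lies over a conjugate of our point.

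The Zariski closure of the $x(r)$ has dimension at most $1$. So the $\tau(r)$ lie in an algebraic set $\mathcal B$ of dimension at most $n_{g-5}+2$. Let $\mathcal U$ be an irreducible analytic component, containing the path, of the intersection of $\mathcal B$ with the preimage of the closure of $S_0$. It has positive dimension. By (AS), the Zariski closure $Y$ of its image satisfies
$$\delta(Y)\le n_{g-5}+1=n_g-5g+11<n_g-2g+1 .$$
By Lemma 2.1, $Y\subset Z$. But $Y$ contains a conjugate of a point outside $Z$, and $Z$ is defined over $\mathbb Q$. This contradiction proves Theorem 1.2. ∎

## 7. Application to Hyperelliptic Curves

We prove Theorem 1.1. The set of curves in its statement is stable under $\operatorname{Aut}\mathbb C$. So each component $S_0$ of its Zariski closure in $\mathcal H_g$ is defined over $\overline{\mathbb Q}$. It is also closed in $\mathcal M_g$, affine, and of dimension at most $2g-1$.

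Suppose $S_0$ is Hodge generic. Then it has positive dimension. By Theorem 1.2 the powers of non-CM elliptic curves are not dense in it, so CM points are dense. By the André–Oort theorem [Tsi18] its closure in $\mathcal A_g$ is special. Being Hodge generic, that closure is all of $\mathcal A_g$, which is impossible for reasons of dimension.

Thus each of the finitely many components lies in a proper special subvariety. Since $\mathcal H_g$ is Hodge generic [A'C79], none of them is $\mathcal H_g$. ∎
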